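\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Alb}{Alb}

\begin{document}

\title{Bend-and-Break on Hurwitz Schemes and\\ Malle's Conjecture in Higher Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count the regular $G$-extensions of $\F_q(x_1,\dots,x_m)$ by the degree of the discriminant. For $m=1$, Malle's conjecture says that the growth is governed by the least index of an element of $G$. We show that for large $m$ it is governed by another invariant, which for a simple group is the least total index of a generating set. For all but finitely many nonabelian simple groups we prove an asymptotic formula for the number of Galois extensions, when $m$ and $q$ are large and a certain Belyi cover is defined over $\F_q$. Almost all of these extensions are pulled back from Belyi covers.
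\end{abstract}

\section{Introduction}

Let $G\leq S_n$ be a nontrivial transitive group, let $q$ be a power of a prime $p\nmid |G|$, and let $K=\F_q(x_1,\dots,x_m)$. By a \emph{$G$-extension} of $K$ we mean a $G$-conjugacy class of continuous homomorphisms $\rho:G_K\to G$ that are surjective on the Galois group of $K\bar\F_q$. The \emph{index} $\ind(g)$ of $g\in G$ is $n$ minus its number of orbits. We write $\ind(G)$ for the least index of a nontrivial element, and $a(G)=1/\ind(G)$. The \emph{discriminant} of $\rho$ is
$$D(\rho)=\prod_P P^{\ind(g_P)},$$
where $P$ runs over the primes of $\F_q[x_1,\dots,x_m]$ and $g_P$ generates an inertia group at $P$. Let $\Z_G(\F_q,m,b)$ be the number of $G$-extensions with $\deg D(\rho)\leq b$.

There are $q^{M(u)}$ polynomials of degree at most $u$, where $M(u)=\binom{\lfloor u\rfloor+m}{m}$. So the natural growth exponent is
$$a_m(G,\F_q)=\limsup_{b\to\infty}\frac1b\Big(m!\,\log_q\Z_G(\F_q,m,b)\Big)^{1/m}.$$

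For $m=1$, the function field form of Malle's conjecture \cite{ma} predicts that this exponent is $a(G)$, and it also predicts a logarithmic factor. Ellenberg and Venkatesh \cite{ev1} derived the prediction from a heuristic for counting points on Hurwitz schemes. T\"urkelli \cite{tu} extended their heuristic to extensions that enlarge the constant field, and corrected the logarithmic factor to account for the counterexample of Kl\"uners \cite{kl}. Over number fields a further correction is needed \cite{wa}. For large $q$, Ellenberg, Tran and Westerland \cite{etw} proved the upper bound with the right exponent, Landesman and Levy \cite{ll} proved T\"urkelli's conjecture, and Santens \cite{sa} determined the leading constant.

The principle behind these results is that the branch locus may be chosen almost freely. If this principle held for $m\geq2$, we would have $a_m(G,\F_q)=a(G)$, as Kummer theory confirms for abelian $G$ when $q\equiv1 \pmod{|G|}$. But the branch divisor of a nonabelian cover of a surface is singular, and we know of no earlier work on the problem for general $G$ in higher dimension. The relevant invariant turns out to be the following.

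\begin{dfn}
Let $e(G)$ be the least positive value of $\deg_w D(\rho)$, where $\rho$ runs over the $G$-extensions of $\Omega(x,w)$ and $\Omega$ over the algebraically closed fields of characteristic $p$.
\end{dfn}

If $G$ is simple, $e(G)$ is the least value of $\sum\ind(g_i)$ over the generating sets $\{g_i\}$ of $G$, see Lemma \ref{lem_e}. We will prove:

\begin{thm}\label{thm_exp}
Let $m\geq4$ and $e=e(G)$. For every $q$ prime to $|G|$, as $b\to\infty$,
$$\log_q\Z_G(\F_q,m,b)\leq(1+o(1))\binom m3\big(e\,a(G)\big)^3\,\frac{(b/e)^m}{m!}.$$
If $\F_q$ contains a finite field depending only on $G$ and $p$, then also
$$\log_q\Z_G(\F_q,m,b)\geq(1+o(1))\frac{(b/e)^m}{m!}.$$
\end{thm}

\begin{cor}\label{cor_exp}
For $q$ as in the second assertion, $\lim_{m\to\infty}a_m(G,\F_q)=1/e(G)$. This limit equals Malle's constant $a(G)$ if and only if $G$ has a central element of index $\ind(G)$.
\end{cor}

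For Galois extensions with simple group we obtain an asymptotic formula. Let $G\neq A_5$ be a nonabelian simple group in its regular representation. Let $s$ be the least integer such that $G$ is generated by an involution and an element of order $s$, and assume $s\leq5$. This excludes only finitely many groups, by work of Miller, Liebeck--Shalev, L\"ubeck--Malle and others; see \cite[Section 1]{ki}. By a \emph{Belyi cover} we will mean a geometrically connected $G$-cover $X\to\PP^1$ branched at $0,1,\infty$, with inertia groups of orders $2$, $s$ and some integer $r(X)$. There are finitely many over $\bar\F_p$, and at least one.

\begin{thm}\label{thm_simple}
With $G$ as above, let $m\geq m_0(G)$ and $q\geq q_0(G,m)$. Suppose that some Belyi cover is defined over $\F_q$. Let $r$ be the least value of $r(X)$ among such covers, and let $\kappa$ be the number of them attaining it. Then $e(G)=(\frac32-\frac1s)|G|$, and as $\delta\to\infty$ through multiples of $r$,
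$$\Z_G\big(\F_q,m,e(G)\delta\big)\sim\frac{\kappa}{q-1}\,q^{\binom{\delta+m}{m}+\binom{\delta/r+m}{m}}.$$
All but a proportion $o(1)$ of these extensions are pullbacks of the $\kappa$ Belyi covers by functions $A/g^r$ with $\deg A\leq\delta$ and $\deg g\leq\delta/r$.
\end{thm}

Thus a typical extension has exactly two branch primes, with inertia of orders $2$ and $s$. We should say plainly that our method needs several variables. It gives nothing new on the open cases of Malle's conjecture over global fields.

The idea is as follows. If a cover of the plane can be deformed while its restrictions to $\nu$ lines stay fixed, then an affine line in a Hurwitz scheme breaks off along each of these lines. Each one takes away at least $e(G)$ from the degree of the discriminant, so $\nu\leq b/e(G)$. This is a version for covers of the bend-and-break of Mori and Miyaoka--Mori \cite{mm}; see \cite{jlr} for the optimal bounds in the classical setting. It follows that a cover is almost determined by its restriction to a grid of side $b/e(G)$.

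In section 2, we construct parameter schemes for covers of the plane and bound their number of components. In section 3, we prove bend-and-break and turn it into a count. In section 4, we show that almost all covers with simple group come from Belyi covers. In section 5, we prove the two theorems, give examples and state a conjecture.

%------------------------------------------------------------------

\section{Hurwitz Schemes of Covers of the Plane}

Throughout, $\Omega$ is an algebraically closed field of characteristic $p$. Implied constants depend only on $G$ and $m$. In this section, we first recall some facts on tame covers. We then bound the number of covers of the plane that cannot be deformed with their restrictions to given lines held fixed.

A \emph{flat} is an affine subspace of an affine space. A \emph{$G$-cover} of a flat is a geometrically connected $G$-torsor over its function field. For such a cover $\rho$, let $B_j=B_j(\rho)$ be the product of the primes whose inertia generator has index $j>0$. We call $B=\prod_j B_j$ the \emph{branch polynomial}; then $D=\prod_j B_j^j$. These polynomials are defined up to scalars. By purity, the torsor is \'etale where $B\neq0$.

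We use the following standard facts about torsors under groups of order prime to $p$. They come from purity, Abhyankar's lemma and Grothendieck's specialization theorem \cite[X, XIII]{sga}.
\begin{enumerate}
\item[(T1)] Pull a torsor back along a map that sends the generic point of a prime divisor $P$ to a smooth point of $B=0$, with inertia generator $g$. If $B$ pulls back to a function of order $v$ along $P$, the inertia at $P$ is generated by $g^v$.
\item[(T2)] Let $\OO$ be a discrete valuation ring with residue field $\Omega$, and let $f\in\OO[x,y]$ have nonzero squarefree reduction. After a finite extension of $\OO$, a torsor on the generic fiber of $\A^2_\OO\setminus\{f=0\}$ extends to this whole scheme. The inertia along a component of the special divisor is conjugate to the inertia along the geometric generic component that specializes to it.
\item[(T3)] Consider a torsor on the complement in $\PP^1_T$ of a divisor finite \'etale over a connected base $T$. Its monodromy groups on the geometric fibers are all conjugate. Applied to $G\times G$, this shows that two $G$-torsors isomorphic on one geometric fiber are isomorphic on all of them.
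\end{enumerate}

A line $L$ is \emph{transversal} to a squarefree polynomial $B$ if $B|_L$ is squarefree of degree $\deg B$. The generic line is transversal.

\begin{lemma}\label{lem_line}
Let $L$ be transversal to $B$ over $\Omega$.
\begin{enumerate}
\item[i.] A $G$-cover with branch polynomial $B$ restricts to a $G$-cover of any flat $F\supseteq L$, with polynomials $B_j|_F$.
\item[ii.] Two $G$-torsors that are \'etale where $B\ne0$ and isomorphic on $L$ are isomorphic.
\item[iii.] At most $|G|^{\deg B+1}$ $G$-covers over $\F_q$ have a given branch polynomial $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Bertini's theorem \cite{jo}, a torsor has the same monodromy group on the geometric generic line as on the whole space. By (T3) the same holds on $L$. With (T1) this gives (i), and applied to $G\times G$ it gives (ii). By (ii) there are at most $|G|^{\deg B}$ geometric covers with given $B$. Each has at most $|Z(G)|$ models over $\F_q$.
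\end{proof}

\begin{dfn}\label{def_move}
Let $\rho$ be a $G$-cover of $\A^2_\Omega$, and let $L_1,\dots,L_\nu$ be distinct lines transversal to $B$. We say that $\rho$ \emph{moves} relative to these lines if there are a curve $T$ over $\Omega$ and a $G$-cover $\rho'$ of the plane over $\overline{\Omega(T)}$, with branch polynomial $B'\in\Omega(T)[x,y]$, such that
$$B'\notin\Omega[x,y],\qquad \deg B'_j=\deg B_j,\qquad B'|_{L_i}=B|_{L_i},\qquad \rho'|_{L_i}\cong\rho|_{L_i}$$
for all $i$ and $j$.
\end{dfn}

\begin{prop}\label{prop_isolated}
Fix distinct lines $L_1,\dots,L_\nu$ and a polynomial $\beta_i$ on each $L_i$. Consider the $G$-covers of $\A^2_\Omega$ with $\deg D\leq b$ for which the $L_i$ are transversal, and which do not move relative to them. At most $\exp(O(b^2\log b))$ polynomials $B$ with $B|_{L_i}=\beta_i$ for all $i$ are branch polynomials of such covers.
\end{prop}

We need a primitive element of small degree.

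\begin{lemma}\label{lem_prim}
Let $\pi:Y\to\PP^2$ be the normalization of $\PP^2$ in a $G$-cover with $\deg D\leq b$. For some $N=O(b)$, there is a section $\theta\in H^0(Y,\pi^*\OO(N))$ with trivial stabilizer in $G$.
\end{lemma}

\begin{proof}
The sheaf $E=\pi_*\OO_Y$ is locally free of rank $|G|$. The preimage $C$ of a general line is a smooth connected curve of genus $g=O(b)$, contained in the smooth locus of $Y$. On that line $E$ is a sum of line bundles of degrees $\leq0$, with total degree $c=1-g-|G|$.

We claim that $\chi(\OO_Y)\geq-g$. Let $S\to Y$ be the minimal resolution, so that $\chi(\OO_Y)\geq\chi(\OO_S)$. If $S$ is birationally ruled, then $\chi(\OO_S)=1-\dim\Alb S$. Otherwise its minimal model has $c_1^2\geq0$ and $c_2\geq-4\dim\Alb S$, and Noether's formula applies. In both cases $\chi(\OO_S)\geq-\dim\Alb S$. Since $C^2>0$, the Hodge index theorem shows that a map from $S$ to an abelian variety contracting $C$ is constant. So the Jacobian of $C$ surjects onto $\Alb S$, which proves the claim.

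For $N\geq-c$ we have $h^2(E(N))=h^0(E^\vee(-N-3))=0$, as one sees on a general line. Hence
$$h^0(E(N))\geq\tfrac12|G|N(N+3)+cN-g.$$
For a subgroup $H\neq1$, the direct summand $E^H$ has rank at most $|G|/2$. Restricting repeatedly to a general line gives $h^0(E^H(N))\leq\frac12|G|\binom{N+2}2$. If $N$ is a large enough multiple of $b$, each $H^0(E^H(N))$ is thus a proper subspace of $H^0(E(N))$. Choose $\theta$ outside their union.
\end{proof}

The \emph{degree} of a reducible variety will mean the sum of the degrees of its components. We use B\'ezout's inequality \cite[Example 8.3.1]{fu}: a subvariety of $\A^N$ defined by equations of degree at most $d$ has degree at most $d^N$. Passing to the closure of a linear projection does not increase the degree.

\begin{proof}[Proof of Proposition \ref{prop_isolated}]
As in \cite{ev2}, we parameterize covers by invariants. Let $V$ be the regular representation, with coordinates $\theta_g$. Embed $V/G$ in affine space by homogeneous invariants $I_1,\dots,I_t$, and put $\Delta=\prod_{g\neq h}(\theta_g-\theta_h)$. The map $V\to V/G$ is a $G$-torsor where $\Delta\neq0$. By Lemma \ref{lem_prim}, each of our covers is the pullback of this torsor by a polynomial map $u:\A^2\to V/G$ of degree $O(b)$.

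Let $f_{a,j}$ be the product of the primes that have multiplicity $a\geq1$ in $\Delta(u)$ and inertia of index $j\geq0$. For suitable constants $c,c'$,
\begin{equation}\label{eq_W}
\Delta(u)=c\prod_{a,j}f_{a,j}^{\,a},\qquad B=c'\prod_{a,\ j>0}f_{a,j},\qquad B|_{L_i}=\beta_i .
\end{equation}
There are $\exp(O(b))$ choices for the degrees of the $f_{a,j}$. For each choice, omit the $f_{a,j}$ of degree $0$. The equations (\ref{eq_W}), together with those of $V/G$, then define a scheme $W$ in the space of $(u,f_{a,j},B,c,c')$. There are $O(b^2)$ variables and the equations have degree $O(b)$. So these schemes have $\exp(O(b^2\log b))$ irreducible components in all.

It remains to show that $\rho$ moves if $B$ is nonconstant on a component through the point given by $\rho$. In that case there is a smooth curve $T\to W$ through this point on which $B$ is nonconstant. After shrinking $T$, the constants $c,c'$ are units, and $\prod f_{a,j}$ is squarefree of constant degree. We get a family of torsors over $T$. By (T2), the inertia along $f_{a,j}$ still has index $j$ on the generic fiber. By purity the family is \'etale where $B\neq0$, and by (T3) its restriction to each $L_i$ is geometrically constant. In particular its generic fiber is geometrically connected, and it is the required $\rho'$.
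\end{proof}

%------------------------------------------------------------------

\section{Bend-and-Break on Hurwitz Schemes}

In this section, we show that a cover cannot move relative to too many lines, and we bound the number of covers that do not move. A cover of $L\times\A^1$ may be viewed as a family of covers of $L$. So the next proposition produces affine lines in a partially compactified Hurwitz scheme.

\begin{prop}\label{prop_bb}
Suppose that $\rho$ moves relative to $L_1,\dots,L_\nu$. Then for each $i$ there is a $G$-cover $\rho_i$ of $L_i\times\A^1_w$ over $\Omega$ that restricts to $\rho|_{L_i}$ at $w=0$, such that
$$\deg_wB(\rho_i)\geq1\ \text{ for all }i,\qquad\sum_i\deg_wB_j(\rho_i)\leq\deg B_j(\rho)\ \text{ for all }j.$$
In particular, $\nu\, e(G)\leq\deg D(\rho)$.
\end{prop}

\begin{proof}
Let $\rho'$ be as in Definition \ref{def_move}. Choose a place of $\Omega(T)$ at which a coefficient of $B'$ has a pole, and extend it to an absolute value on $\overline{\Omega(T)}$. The residue field is $\Omega$. Give polynomials the Gauss norm, which is unchanged by affine substitutions over $\Omega$. Then $|B'|>1$.

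Fix $i$ and take coordinates with $L_i=\{y=0\}$. Write $B'=\sum_k b_k(x)y^k$ and $d=\deg B$. Here $b_0=B(x,0)\in\Omega[x]$ is squarefree of degree $d$, and $\deg b_k\leq d-k$. Choose $\lambda$ with
$$|\lambda|=\min_{k\geq1}|b_k|^{-1/k}<1 .$$
Then $B'(x,\lambda w)$ has norm $1$, and its reduction $\bar B(x,w)$ involves $w$. As a polynomial in $x$, $\bar B$ has degree $d$ and constant leading coefficient. Since $\bar B(x,0)=b_0$, it follows that $\bar B$ is squarefree.

Scale $B'_j$ so that $B'_j(x,0)=B_j(x,0)$. The polynomials $B'_j(x,\lambda w)$ have norm at least $1$, and their product has norm $1$. So each has norm $1$. By (T2), the cover $\rho'$, written in the coordinates $(x,w)$, reduces to a torsor $\rho_i$ with
\begin{equation}\label{eq_bubble}
B_j(\rho_i)=\text{the reduction of }B'_j(x,\lambda w).
\end{equation}
By (T3), $\rho_i$ restricts to $\rho|_{L_i}$ at $w=0$. It is therefore connected.

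Now write $B'_j=\sum_k b_{jk}(x)y^k$, and let $k_0$ be the least $k$ for which $|b_{jk}|$ is maximal. Since $|\lambda|<1$, we have $\deg_wB_j(\rho_i)\leq k_0$. On the other hand, scale $B'_j(x,y)$ to norm $1$ and let $\tilde B_j$ be its reduction. Up to a scalar, $\tilde B_j$ does not depend on $i$, and $k_0$ is the multiplicity of $L_i$ in it. These multiplicities add up to at most $\deg B_j$.
\end{proof}

We now pass to $\A^m$ with $m\geq4$. Let $\mathcal S$ be a set of $G$-covers of $\A^m$ over $\F_q$ with $\deg D\leq b$ and $\deg B\leq d$. Let $\nu,k\leq 2b$ be positive integers. Suppose that each $\rho\in\mathcal S$ comes with a nonzero polynomial $\Theta_\rho$ on $(\A^m)^3$ over $\bar\F_q$, of degree at most $\Xi$, where $\Xi\geq 1$. We require that $x$ and $y$ span a line transversal to $B(\rho)$ whenever $\Theta_\rho(x,y,z)\neq0$. A flat $F$ over $\bar\F_q$ is \emph{admissible} for $\rho$ if $\Theta_\rho$ does not vanish identically on $F^3$.

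\begin{dfn}
A \emph{configuration} for $\rho$ is an admissible flat $F$ of dimension at least $4$, together with distinct admissible hyperplanes $H_1,\dots,H_\nu$ of $F$, divided into blocks of size at most $k$, such that:
\begin{enumerate}
\item[i.] two hyperplanes from different blocks meet in an admissible flat of codimension $2$ in $F$;
\item[ii.] three hyperplanes not all in one block meet in codimension $3$ in $F$.
\end{enumerate}
The $H_i$ cut transversal lines $L_i$ on the geometric generic plane $\Pi$ of $F$. We say that $\rho$ is \emph{rigid} if there is no configuration for which $\rho|_\Pi$ moves relative to the $L_i$.
\end{dfn}

\begin{prop}\label{prop_count}
Suppose that every $\rho\in\mathcal S$ is rigid, that $q^k\geq(b^{m+2}\Xi)^2$, and that $b$ is large. Then
$$\log_q|\mathcal S|\leq\frac{(\nu+(m+1)k)^{m-3}}{(m-3)!}\binom{d+3}3+O(b^{m-2}\log b).$$
\end{prop}

\begin{proof}
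We use a random Galois-stable version of the interpolation grid of Chung and Yao \cite{cy}. Put $J=\lceil\nu/k\rceil+m$, so that $Jk\leq\nu+(m+1)k=O(b)$. Choose $J$ affine linear functions over $\F_{q^k}$ independently and uniformly. The $k$ conjugates of one of them over $\F_q$ form a \emph{block}. A \emph{grid flat} is the zero set of at most $m-2$ of these $Jk$ functions, taken from distinct blocks. For a given $\rho$, consider the conditions:
\begin{enumerate}
\item[(a)] any $c\leq m$ of the functions that come from at least $c-1$ blocks have independent linear parts;
\item[(b)] every grid flat is admissible for $\rho$.
\end{enumerate}
Two conjugate linear parts are dependent only if they vanish or their projective class is defined over a proper subfield. This has probability $O(kq^{-k/2})$. Functions from distinct blocks are independent and uniform, so each instance of (a) fails with probability $O(kq^{-k/2})$.

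Conditionally on having the expected codimension, a grid flat is uniform among the $\F_{q^k}$-flats of its dimension, which is at least $2$. A random noncollinear triple of its $\F_{q^k}$-points is then uniform among all such triples in $\A^m$. By the Schwartz--Zippel bound, the flat is inadmissible with probability $O(\Xi q^{-k})$.

There are $O(b^m)$ conditions, so (a) and (b) both hold with probability $1-O(1/b)$. Hence one choice of functions satisfies them for at least half of $\mathcal S$. Keep only this half, and choose a branch polynomial $B$ over $\F_q$ for each of its members.

There are at most $(Jk)^{m-3}/(m-3)!$ grid flats of dimension $3$, and they form a Galois-stable set. So the kernel of the linear map restricting a polynomial of degree at most $d$ to all of them is defined over $\F_q$. The rank of this map is at most the first term in the proposition. This bounds $\log_q$ of the number of possibilities for the restrictions of $B$ to the grid flats of dimension $3$.

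We now reveal $B|_F$ for the larger grid flats $F$, in order of increasing dimension, ending with $F=\A^m$. At least $\nu$ functions belong to blocks not used by $F$. By (a) and (b), any $\nu$ of them cut out a configuration in $F$. The polynomials $B|_{H_i}$ are already known, and $\rho|_\Pi$ does not move. By Proposition \ref{prop_isolated} there are $\exp(O(b^2\log b))$ possibilities for $B|_\Pi$, and $B|_\Pi$ determines $B|_F$. There are $O(b^{m-4})$ such flats. Lemma \ref{lem_line}(iii) completes the proof.
\end{proof}

Finally, we relate $e(G)$ to generating sets. For $N\leq G$, let $\gamma(N)$ be the least value of $\sum\ind(g_i)$ over the generating sets of $N$.

\begin{lemma}\label{lem_e}
Let $\rho$ be a $G$-cover of the $(x,w)$-plane over $\Omega$ with $\deg_wD>0$. Consider its restriction to the $w$-line over $\overline{\Omega(x)}$. This is ramified at every root of $B$. Suitable inertia generators $g_i$ at these roots generate a normal subgroup $N\neq1$ of $G$, and
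$$\deg_wD=\sum_ip^{a_i}\ind(g_i),$$
where $p^{a_i}$ is the multiplicity of the $i$th root. Moreover:
\begin{enumerate}
\item[i.] $\min_{1\neq N\trianglelefteq G}\gamma(N)\leq e(G)\leq\gamma(G)$.
\item[ii.] $e(G)\leq\ind(g)$ for every central $g\neq1$. If $e(G)<2\ind(G)$, equality holds for some such $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
The roots of an irreducible polynomial have $p$-power multiplicity, so by (T1) the inertia groups are unchanged on the $w$-line. The geometric monodromy group $N$ of this line is normal in the arithmetic monodromy group $G$. By tameness it is generated by inertia at the finite branch points. This proves the first assertions and the lower bound in (i). For the upper bound, the tame Riemann existence theorem gives a $G$-cover of the $w$-line over $\Omega$ whose discriminant has degree $\gamma(G)$.

If $g$ is central, twist a $G$-cover of the $x$-line by the Kummer character of $w$ with image $\langle g\rangle$. The result is connected, as one sees at $w=1$, and has $\deg_wD=\ind(g)$. Conversely, if $\deg_wD<2\ind(G)$, then $B$ has a single root, which is rational over $\Omega(x)$. Its inertia group is $N$ and its decomposition group is $G$. The latter acts on tame inertia through the cyclotomic character, which is trivial. So $N$ is central.
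\end{proof}

%------------------------------------------------------------------

\section{Pullbacks of Belyi Covers}

In this section, $G$ and $s$ are as in Theorem \ref{thm_simple}. Put $\omega=\frac32-\frac1s\leq\frac{13}{10}$ and $\eta=\frac1{1000}$. An element of order $t$ has index $(1-\frac1t)|G|$. Consider a generating tuple of nontrivial elements. If it is a pair of orders $2$ and $s$, its total index is $\omega|G|$. Any other such tuple has total index at least
\begin{equation}\label{eq_gap}
\min\Big(\frac32-\frac1{s+1},\ \frac43,\ \frac32\Big)|G|\ \geq\ \Big(\omega+\frac1{30}\Big)|G| .
\end{equation}
In particular $e(G)=\omega|G|$. A spherical or Euclidean triangle group is solvable or $A_5$. So every Belyi cover $X$ has genus at least $2$. Since also $r(X)\geq s$, we have $r(X)\geq5$.

Fix a large integer $\delta$. We study the covers with $\deg D\leq b=\omega|G|\delta$. Write $B=PQR$, where $P$ collects the primes with inertia of order $2$, $Q$ those with inertia of order $s$, and $R$ the rest. Then
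\begin{equation}\label{eq_budget}
\tfrac12\deg P+(1-\tfrac1s)\deg Q+\tfrac12\deg R\leq\omega\delta .
\end{equation}

\begin{dfn}
Such a cover $\rho$ is \emph{balanced} if $|\deg P-\delta|$, $|\deg Q-\delta|$ and $\deg R$ are at most $\eta\delta$. A \emph{Belyi structure} on a balanced cover of a flat over $\Omega$ is a pair $(X,\varphi)$, with $X$ an isomorphism class of Belyi covers and $\varphi$ a nonconstant rational function, such that
$$\rho\cong\varphi^*X\qquad\text{and}\qquad\frac{\varphi}{\varphi-1}=\frac{PV}{QU}$$
for some nonzero polynomials $U,V$ of degree at most $\eta\delta$.
\end{dfn}

The purpose of this section is to prove the following proposition.

\begin{prop}\label{prop_belyi}
Let $m\geq m_0(G)$ and $q\geq q_0(G,m)$, and let $\delta$ be large. With at most $q^{M(\delta)/2}$ exceptions, every $G$-cover of $\A^m$ over $\F_q$ with $\deg D\leq b$ is balanced and has exactly one Belyi structure over $\bar\F_q$.
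\end{prop}

We will apply Proposition \ref{prop_count} with
$$\nu=\Big\lceil\Big(1-\frac{\eta}{104}\Big)\delta\Big\rceil,\qquad k=\Big\lceil\frac{\eta\delta}{208(m+1)}\Big\rceil .$$
We need three lemmas. For a balanced cover, call a triple of points $(x,y,z)$ \emph{linked} if the lines $xy$ and $xz$ are transversal, and the restrictions of the cover to them have Belyi structures whose functions take the same value at $x$.

\begin{lemma}\label{lem_linked}
Suppose that $\rho|_\Pi$ moves relative to the lines $L_i$ of a configuration. Then $\rho$ is balanced. Moreover, for some $i,j$ in different blocks, the generic point of $(H_i\cap H_j)\times H_i\times H_j$ is linked.
\end{lemma}

\begin{proof}
We work on $\Pi$, with the notation of the proof of Proposition \ref{prop_bb}. Call $i$ \emph{minimal} if $P(\rho_i)$ and $Q(\rho_i)$ have degree $1$ in $w$ and $R(\rho_i)$ has degree $0$ in $w$. Let $\mu$ be the number of minimal $i$. By Lemma \ref{lem_e}, (\ref{eq_gap}) and Proposition \ref{prop_bb},
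$$\omega\nu+\tfrac1{30}(\nu-\mu)\leq\omega\delta,\qquad\text{so}\qquad\delta-\mu\leq40(\delta-\nu).$$
The same proposition gives $\deg P\geq\mu$ and $\deg Q\geq\mu$. Hence (\ref{eq_budget}) implies
\begin{equation}\label{eq_small}
(\deg P-\mu)+(\deg Q-\mu)+\deg R\leq2\omega(\delta-\mu)\leq\eta\delta .
\end{equation}
So $\rho$ is balanced.

Let $P',Q'$ be the polynomials of $\rho'$. On each $L_i$, $P'$ is a scalar multiple of $P$. Lines from different blocks meet at a point where $B\neq0$, so these scalars are all equal. The same holds for $Q'$. If $\Lambda$ is an equation of $\bigcup L_i$, we may therefore write
$$P'=P+\Lambda U',\qquad Q'=Q+\Lambda V'.$$
By (\ref{eq_small}), $U'$ and $V'$ have degree at most $\eta\delta$.

Let $i$ be minimal, and put $\Lambda_i=(\Lambda/y)|_{L_i}$. By (\ref{eq_bubble}), and since $|\lambda|<1$,
$$P(\rho_i)=P|_{L_i}+wE,\qquad Q(\rho_i)=Q|_{L_i}+wE',$$
where $E$ and $E'$ are the reductions of $\lambda\Lambda_iU'|_{L_i}$ and $\lambda\Lambda_iV'|_{L_i}$. Both are nonzero, so $U'V'\neq0$. Choose scalars $u,v$ such that $U'/u$ and $V'/v$ have norm $1$, and let $U,V$ be their reductions. Call a minimal $i$ \emph{good} if $UV|_{L_i}\neq0$. At least $\mu-2\eta\delta$ indices are good. For a good $i$ we have $|\lambda u|=|\lambda v|=1$. We may thus take $u=v$, and then $E'/E=(V/U)|_{L_i}$ for every good $i$.

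Let $i$ be good. Over $\Omega(x)$, the finite branch points of $\rho_i$ on the $w$-line are $w_P=-P/E$ and $w_Q=-Q/E'$. So over $\overline{\Omega(x)}$ it is the pullback of a Belyi cover $X_i$ by $(w-w_P)/(w_Q-w_P)$. The isomorphism is unique because $Z(G)=1$, so it is defined over $\Omega(x)$. Setting $w=0$, we find $\rho|_{L_i}\cong\varphi_i^*X_i$ with
$$\frac{\varphi_i}{\varphi_i-1}=\frac{w_P}{w_Q}=\frac{PV}{QU}\Big|_{L_i}.$$

Fix a good $i$. The lines $L_j$ from other blocks meet $L_i$ in distinct points, and $UV$ vanishes at no more than $2\eta\delta$ of them. Since $\mu-4\eta\delta-k>0$, some good $j$ in another block has $UV\neq0$ at the point $L_i\cap L_j$. There $\varphi_i$ and $\varphi_j$ agree. As $\Pi$ is generic, this point, together with generic points of $L_i$ and $L_j$, is a generic point of $(H_i\cap H_j)\times H_i\times H_j$.
\end{proof}

\begin{lemma}\label{lem_theta}
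Let $\rho$ be a balanced cover of $\A^m$ over $\F=\bar\F_q$ with no Belyi structure. Then the linked triples lie on a hypersurface of $(\A^m)^3$, defined over $\F$, of degree $\exp(O(\delta))$.
\end{lemma}

\begin{proof}
We first show that the generic triple $(x,y,z)$ is not linked. Suppose that it is. Let $L$ be the line $xy$, with field of definition $\F(L)$, and let $(X,\varphi)$ be the structure on it. A curve has only finitely many nonconstant maps of bounded degree to a curve of genus at least $2$. So $\varphi$ is defined over $\overline{\F(L)}$, and $t=\varphi(x)$ lies in $\overline{\F(L)}(x)$, the function field of the geometric generic line. The same argument applies to the line $xz$. Hence
$$t\in\overline{\F(x,y)}\cap\overline{\F(x,z)}=\overline{\F(x)}.$$
Let $a$ be least with $t^{p^a}$ separable over $\F(x)$. By Bertini's theorem, its minimal polynomial stays irreducible over $\overline{\F(L)}(x)$. So $t^{p^a}\in\F(x)$. If $a>0$, this function has nonzero differential, hence nonzero differential on $L$, where it is a $p$th power. So $a=0$, and $\varphi$ is the restriction to $L$ of a rational function $t$ on $\A^m$. By Lemma \ref{lem_line}(ii), $\rho\cong t^*X$. Coprime polynomials keep their degrees and stay coprime on $L$, so $(X,t)$ is a Belyi structure. This is a contradiction.

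Now we bound the degree. Parameterize the line $L=xy$ by $x+\tau(y-x)$. Given a structure $(X,\varphi)$ on it, write $\varphi=A/C$ with coprime binary forms of degree at most $2\delta$, and factor
$$A=A_0^2A_1,\qquad A-C=E_0^s\prod_{0<a<s}E_a^a,\qquad C=C_0^{r(X)}\prod_{0<a<r(X)}C_a^a,$$
where the product of the forms with positive subscript is squarefree. This product cuts out the branch locus of $\varphi^*X$. So on the affine line we have, for a constant $c$,
$$A_1\prod_{a>0}E_a\prod_{a>0}C_a=c\,B|_L,\qquad A\,U\,Q|_L=(A-C)\,V\,P|_L .$$
Write the same equations for the line $xz$, and add the equation saying that the two functions agree at $\tau=0$. There are $\delta^{O(1)}$ choices for the two Belyi covers and for the degrees of the forms. Each choice gives a variety whose coordinates are $x,y,z$ and the coefficients of the auxiliary polynomials. Adjoin as further variables the powers, up to the $3\delta$th, of the coordinates of $x$, $y-x$ and $z-x$. Then there are $O(\delta)$ variables and all equations have degree $O(1)$. So these varieties have total degree $\exp(O(\delta))$.

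Restrict to the open set where both lines are transversal and where, for each of them, $A$ and $C$ are coprime and $c,U,V$ are nonzero. Along any smooth curve mapping to this open set, the torsors $\varphi^*X$ form a family that is \'etale where $B|_L\neq0$, by (T1) and purity. By (T3), the condition $\rho|_L\cong\varphi^*X$ holds either at every point of an irreducible component or at none. The same is true for the second line. So the set of linked triples is the projection of a union of components. By the first part it is not dense. Its closure is therefore contained in a hypersurface of degree $\exp(O(\delta))$.
\end{proof}

\begin{lemma}\label{lem_two}
Let $m\geq m_0(G)$ and $q\geq q_0(G,m)$, and let $\delta$ be large. At most $q^{M(\delta)/3}$ balanced covers of $\A^m$ over $\F_q$ have two distinct Belyi structures over $\bar\F_q$.
\end{lemma}

\begin{proof}
Let $(X,\varphi)$ and $(X',\varphi')$ be the structures, with polynomials $U,V$ and $U',V'$. We claim that $B$ divides a nonzero polynomial $\Phi(f_1,\dots,f_N)$ with all $\deg f_i\leq3\delta/5$. Here $\Phi$ belongs to a fixed finite list, and $N$, $\deg\Phi$ and the length of the list are bounded in terms of $G$.

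{\it Case $1$}: $\varphi\neq\varphi'$. Put $C=PV-QU$, so that $\varphi=PV/C$. A prime factor of $C$ that does not divide $UVR$ does not divide $PQ$ either. It is thus a pole of $\varphi$ but not a branch prime, and so its multiplicity in $C$ is divisible by $r(X)$. Hence
$$C=g^{r(X)}\prod_{0<a<r(X)}z_a^a,\qquad\deg g\leq\delta/4,\quad\deg z_a\leq3\eta\delta,$$
and similarly for $C'=PV'-QU'$. Since $U'V-UV'\neq0$, the claim follows from
$$P(U'V-UV')=U'C-UC',\qquad Q(U'V-UV')=V'C-VC'.$$

{\it Case $2$}: $\varphi=\varphi'$ and $X\not\cong X'$. Then $\varphi$ lifts to a component of the finite \'etale cover $\mathrm{Isom}(X,X')$ of $\PP^1\setminus\{0,1,\infty\}$. This component has degree between $2$ and $|G|$, and it is rational by L\"uroth's theorem. So $\varphi=F_1(A_0,C_0)/F_2(A_0,C_0)$, where $(F_1,F_2)$ is one of boundedly many pairs of coprime binary forms of degree at least $2$. The coprime polynomials $A_0,C_0$ have degree at most $(1+2\eta)\delta/2$. Now $P$ divides $UF_1(A_0,C_0)$ and $Q$ divides $V\cdot(F_1-F_2)(A_0,C_0)$. This proves the claim.

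For each $\Phi$, the variety of tuples $(f_1,\dots,f_N,B,B^*)$ with $BB^*=\Phi(f_1,\dots,f_N)\neq0$ has dimension at most $NM(3\delta/5)+1$. By B\'ezout's inequality its closure has degree $\exp(O(\delta^m))$. The same bounds hold for its projection to the space of $B$. An affine variety over $\bar\F_q$ of dimension $t$ has at most $q^t$ times its degree points with coordinates in $\F_q$. Choose $m$ with $N(3/5)^m\leq1/4$, then take $q$ large, and apply Lemma \ref{lem_line}(iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_belyi}]
Let $\mathcal S$ be the set of covers that are unbalanced or have no Belyi structure. For $\rho\in\mathcal S$, let $\Theta_\rho$ be the product of the leading coefficient and the discriminant of $B(x+\tau(y-x))$ as a polynomial in $\tau$. If $\rho$ is balanced, multiply it by an equation of the hypersurface of Lemma \ref{lem_theta}.

Every $\rho\in\mathcal S$ is rigid. Otherwise, by Lemma \ref{lem_linked}, $\rho$ is balanced and $\Theta_\rho$ vanishes on $(H_i\cap H_j)\times H_i\times H_j$. This contradicts the admissibility of $H_i\cap H_j$.

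We may take $\Xi=\exp(O(\delta))$, so $q^k\geq(b^{m+2}\Xi)^2$ if $q\geq q_0(G,m)$. Proposition \ref{prop_count} with $d=3\delta$ gives
$$\log_q|\mathcal S|\leq\Big(27\binom m3\Big(1-\frac\eta{208}\Big)^{m-3}+o(1)\Big)M(\delta).$$
This is at most $M(\delta)/3$ when $m$ is large. Lemma \ref{lem_two} bounds the remaining exceptions.
\end{proof}

%------------------------------------------------------------------

\section{Malle's Conjecture in Higher Dimension}

In this section, we prove the results stated in the introduction and work out some examples.

\begin{proof}[Proof of Theorem \ref{thm_exp}]
Let $\mathcal S$ be the set of all covers with $\deg D\leq b$. Take $\nu=\lfloor b/e\rfloor+1$ and $d=\lfloor a(G)b\rfloor$. Let $\Theta_\rho$ be the product of the leading coefficient and the discriminant of $B(x+\tau(y-x))$. Then $\Xi=O(b^2)$, and we can take $k=O(\log b)$. Every cover is rigid by Proposition \ref{prop_bb}. So Proposition \ref{prop_count} gives
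$$\log_q\Z_G(\F_q,m,b)\leq(1+o(1))\frac{(b/e)^{m-3}}{(m-3)!}\cdot\frac{(a(G)b)^3}{6},$$
which is the upper bound.

For the lower bound, take a cover of the $(x,w)$-plane with $\deg_wD=e$. By spreading out and specializing, we get such a cover $\rho_0$ over a finite field, which we assume is contained in $\F_q$. For a large integer $\delta$, consider the polynomials
$$f=x_2+x_3^\delta+x_4\,g(x_1,\dots,x_m),\qquad\deg g\leq\delta-1,$$
and let $\rho_f$ be the pullback of $\rho_0$ by $(x_1,f)$. It is geometrically connected, since it restricts to $\rho_0$ on the plane $x_3=\dots=x_m=0$. The map $(x_1,f)$ contracts no divisor to a point. So, by (T1), $D(\rho_f)$ divides $D(\rho_0)(x_1,f)$. The degree of the latter exceeds $e\delta$ by at most a constant depending on $\rho_0$. Take $\delta\sim b/e$ such that this degree is at most $b$.

Fix a root $w_0\in\overline{\F_q(x_1)}$ of $B(\rho_0)(x_1,w)$. Over this field $f-w_0$ is irreducible, because its restriction $x_2+x_3^\delta-w_0$ is irreducible of the same degree. By Lemma \ref{lem_e} and (T1), $f-w_0$ is one of the at most $b$ irreducible factors of $B(\rho_f)$, normalized by its coefficient of $x_2$. So each cover arises from at most $b$ polynomials $f$, and $\Z_G(\F_q,m,b)\geq q^{M(\delta-1)}/b$.
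\end{proof}

Corollary \ref{cor_exp} follows by taking $m$th roots and using Lemma \ref{lem_e}(ii).

\begin{proof}[Proof of Theorem \ref{thm_simple}]
Consider the triples $(X,A,g)$ over $\F_q$ with $r(X)=r$, $\deg A\leq\delta$, and $g$ monic (for a fixed monomial order) of degree at most $\delta/r$. Their number is
$$\mathcal N=\kappa\,q^{M(\delta)}\,\frac{q^{M(\delta/r)}-1}{q-1}.$$
We must show that $\Z_G(\F_q,m,e(G)\delta)\sim\mathcal N$.

Almost all polynomials of large degree in two or more variables are geometrically irreducible. So for all but $o(\mathcal N)$ triples, $A$ and $A-g^r$ are geometrically irreducible of degree $\delta$. For such a triple put $\varphi=A/g^r$. If $\varphi^*X$ were geometrically disconnected, $\varphi$ would factor through $X/H$ for a proper subgroup $H$, and hence through a rational function of degree at least $2$. Then $A$ would be a product of polynomials of degree at most $\delta/2$, which it is not. Thus $\varphi^*X$ is a balanced $G$-cover with $P=A$, $Q=A-g^r$ and $R=1$, and $(X,\varphi)$ is a Belyi structure on it.

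Distinct triples of this kind give distinct pairs $(X,\varphi)$. Any one cover arises from at most $\kappa q^2$ of them, since it determines $P$ and $Q$ up to scalars. By Proposition \ref{prop_belyi}, the triples give $(1+o(1))\mathcal N$ distinct covers.

It remains to show that there are $o(\mathcal N)$ other covers. By Proposition \ref{prop_belyi}, we need only count those with a unique Belyi structure $(X,\varphi)$. This structure is fixed by Frobenius. As $Z(G)=1$, the cover $X$, the function $\varphi$ and the isomorphism $\rho\cong\varphi^*X$ are all defined over $\F_q$. In particular $r(X)\geq r$.

Write $\varphi=A/C$ in lowest terms and put $E=A-C$, so that $A/E=PV/(QU)$. Factor $A=A_1A_2$, where $A_1$ is the product of the simple prime factors of $A$, and likewise $E=E_1E_2$. Every prime factor of $P$ not dividing $UV$ divides $A_1$, and $A_2$ divides $V^2$. Similar statements hold for $E$. So
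$$\deg A_1,\ \deg E_1\geq(1-3\eta)\delta,\qquad\deg A_2,\ \deg E_2\leq2\eta\delta .$$
Write $C=g^{r(X)}z$ with $z$ free of $r(X)$th powers, and let $\zeta$ be the degree of the radical of $z$. Put
$$t=\min(\deg A_1-\deg E_2,\ \deg E_1-\deg A_2),\qquad\sigma=\delta-t\leq5\eta\delta .$$
The primes of $A_1$ have inertia of order $2$, those of $E_1$ have inertia of order $s$, and those of $z$ are ramified. Hence $\frac12\deg A_1+(1-\frac1s)\deg E_1+\frac12\zeta\leq\omega\delta$, which gives
$$(\deg A_1-t)+(\deg E_1-t)+\zeta\leq2\omega\sigma .$$
It follows that $\sigma\geq0$ and that
$$\deg A_2,\ \deg E_2,\ \zeta\leq3\sigma,\qquad\deg A,\ \deg E,\ \deg C\leq\delta+2\sigma .$$

{\it Case $1$}: $\sigma=0$. After rescaling, $\varphi=A/g^{r(X)}$ with $\deg A\leq\delta$ and $\deg g\leq\delta/r(X)$. If $r(X)=r$, the cover comes from one of our triples. The pairs $(X,\varphi)$ with $r(X)>r$ number $o(\mathcal N)$.

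{\it Case $2$}: $\sigma\geq1$. Fix $X$ and the degrees of $A_1,A_2,E_1,E_2$, in $\delta^{O(1)}$ ways. There are at most $|G|^{3\sigma}q^{3M(3\sigma)}$ choices for $(A_2,E_2,z)$ and at most $q^{M((\delta+2\sigma)/r)}$ choices for $g$. Since $A_2$ and $E_2$ are coprime, the equation $A_1A_2-E_1E_2=C$ then determines $A_1$ modulo $E_2$, and $E_1$ modulo $A_2$. This leaves at most $q^{M(\delta-\sigma)}$ choices.

For large $\delta$ we have $\delta-\sigma\geq0.99\delta$, while $3\sigma+m$ and $(\delta+2\sigma)/r+m$ are at most $\delta/4$. Using $M(u)-M(u-1)=\binom{u+m-1}{m-1}$, we get
\begin{align*}
M(\delta)-M(\delta-\sigma)&\geq\sigma\,\frac{(0.99\delta)^{m-1}}{(m-1)!},\\
M\Big(\frac{\delta+2\sigma}r\Big)-M\Big(\frac\delta r\Big)+3M(3\sigma)&\leq3+10\sigma\,\frac{(\delta/4)^{m-1}}{(m-1)!}.
\end{align*}
So the number of covers with a given $\sigma\geq1$ is at most $\mathcal Nq^{-c\sigma\delta^{m-1}}$, for some $c>0$ depending only on $m$. The sum over $\sigma$ is $o(\mathcal N)$.
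\end{proof}

Since $\Z_G$ is increasing in $b$, we get the exact exponent.

\begin{cor}
Under the hypotheses of Theorem \ref{thm_simple}, as $b\to\infty$,
$$\log_q\Z_G(\F_q,m,b)\sim(1+r^{-m})\frac{(b/e(G))^m}{m!},\qquad\text{so}\qquad a_m(G,\F_q)=\frac{(1+r^{-m})^{1/m}}{e(G)}.$$
\end{cor}

For the simple group of order $168$, almost all extensions come from the Klein quartic.

\begin{cor}
Let $G=\mathrm{PSL}_2(\F_7)$ in its regular representation. Let $m$ be large, and let $q$ be large in terms of $m$, prime to $6$, and congruent to $1$, $2$ or $4$ modulo $7$. Then, as $\delta\to\infty$ through multiples of $7$,
$$\Z_G(\F_q,m,196\,\delta)\sim\frac2{q-1}\,q^{\binom{\delta+m}m+\binom{\delta/7+m}m}.$$
\end{cor}

\begin{proof}
Here $s=3$, so $e(G)=196$ and every $r(X)$ is at least $7$. There are two classes of elements of order $7$, and each belongs to a rigid triple of type $(2,3,7)$. Both classes are stable under $q$th powers, so both covers are defined over $\F_q$. Thus $r=7$ and $\kappa=2$.
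\end{proof}

For Kl\"uners' group, Malle's prediction over a global field fails by a logarithm. In high dimension, the exponent for regular extensions is already different.

\begin{cor}
Let $q$ be as in Corollary \ref{cor_exp}. For $G=C_3\wr C_2\leq S_6$ we have $a_m(G,\F_q)\to1/4$, while $a(G)=1/2$. For $G=S_n$ we have $a_m(G,\F_q)\to1/(n-1)$, while $a(G)=1$.
\end{cor}

\begin{proof}
The group $C_3\wr C_2$ has $\ind(G)=2$, and its nontrivial central elements have index $4$. So $e(G)=4$ by Lemma \ref{lem_e}(ii). Every nontrivial normal subgroup $N$ of $S_n$ is transitive, so $\gamma(N)\geq n-1=\gamma(S_n)$. Now apply Lemma \ref{lem_e}(i).
\end{proof}

We conclude with a conjecture. In the proof of Theorem \ref{thm_simple}, the size of $q$ was used only to absorb the B\'ezout bounds of Lemmas \ref{lem_theta} and \ref{lem_two}. The upper bound of Theorem \ref{thm_exp} needs no such hypothesis. This suggests the following, which we have not been able to prove.

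\begin{con}
For $m\geq m_0(G)$, the formula of Theorem \ref{thm_simple} holds for every $q$ prime to $|G|$ over which some Belyi cover is defined.
\end{con}

\begin{thebibliography}{99}

\bibitem{cy} K. C. Chung and T. H. Yao, \emph{On lattices admitting unique Lagrange interpolations}, SIAM J. Numer. Anal. 14 (1977).

\bibitem{etw} J. S. Ellenberg, T. Tran and C. Westerland, \emph{Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.

\bibitem{ev1} J. S. Ellenberg and A. Venkatesh, \emph{Counting extensions of function fields with bounded discriminant and specified Galois group}, in Geometric Methods in Algebra and Number Theory, Progr. Math. 235, Birkh\"auser, 2005.

\bibitem{ev2} J. S. Ellenberg and A. Venkatesh, \emph{The number of extensions of a number field with fixed degree and bounded discriminant}, Ann. of Math. 163 (2006).

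\bibitem{fu} W. Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.

\bibitem{sga} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{jo} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progr. Math. 42, Birkh\"auser, 1983.

\bibitem{jlr} E. Jovinelly, B. Lehmann and E. Riedl, \emph{Optimal bounds in Bend-and-Break}, arXiv:2509.08065.

\bibitem{ki} C. S. H. King, \emph{Generation of finite simple groups by an involution and an element of prime order}, arXiv:1603.04717.

\bibitem{kl} J. Kl\"uners, \emph{A counter example to Malle's conjecture on the asymptotics of discriminants}, C. R. Math. Acad. Sci. Paris 340 (2005).

\bibitem{ll} A. Landesman and I. Levy, \emph{Homological stability for Hurwitz spaces and applications}, arXiv:2503.03861.

\bibitem{ma} G. Malle, \emph{On the distribution of Galois groups, II}, Experiment. Math. 13 (2004).

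\bibitem{mm} Y. Miyaoka and S. Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. 124 (1986).

\bibitem{sa} T. Santens, \emph{The leading constant in Malle's conjecture over function fields}, arXiv:2512.12838.

\bibitem{tu} S. T\"urkelli, \emph{Connected components of Hurwitz schemes and Malle's conjecture}, arXiv:0809.0951.

\bibitem{wa} J. Wang, \emph{Counterexamples for T\"urkelli's modification on Malle's conjecture}, arXiv:2502.04261.

\end{thebibliography}

\end{document}
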